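\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bp}{\mathbf p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathsf d}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\Rtree}{\mathcal R^{\mathrm{tree}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The exact logarithmic correction to resistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

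\begin{document}
\maketitle

\begin{abstract}
We determine the growth of the electrical resistance in the trace of the incipient infinite oriented branching random walk in $\Z^6\times\Z_+$. The expected resistance from the root to level $n$ is asymptotic to a positive constant times $n(\log n)^{-1/3}$, provided the progeny distribution has a third moment and the symmetric step distribution has a second moment. This proves a conjecture of J\'arai and Mata L\'opez and identifies the exponent in it.\\
\emph{Key-words:} electrical resistance; branching random walk; critical dimension\\
\emph{MSC 2020:} 60K50 (Primary) 60J80, 82C41, 31C20 (Secondary)
\end{abstract}

\section{Introduction}

Run a critical branching random walk on $\Z^d$ from one particle at the origin $o$, conditioned never to die out. Record each birth as an edge in space-time, from the position of the parent to the position of the child one time unit later. The resulting multi-graph is the \emph{trace}. Give every edge unit resistance, let $\cR_n$ be the effective resistance from $(o,0)$ to level $n$, and put $R(n)=\E\cR_n$. Let $\Rtree_n$ be the resistance from the root to generation $n$ in the family tree itself.

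Barlow, J\'arai, Kumagai and Slade \cite{BJKS08} proved that $R(n)\asymp n$ for $d>6$, and J\'arai and Nachmias \cite{JN14} proved that $R(n)=O(n^{1-\alpha})$ for $d\le5$, with $\alpha>0$. For $d=6$, J\'arai and Mata L\'opez \cite{JM22} obtained $R(n)=O(n\log^{-\xi}n)$ with an unspecified small $\xi>0$, for steps with exponential tails. They conjectured that $R(n)\asymp n\log^{-\xi'}n$ for a universal $\xi'$. We prove this with $\xi'=1/3$, in the stronger form of an asymptotic equivalence.

\begin{theorem}\label{thm:expected}
Let $d=6$. Suppose that the progeny distribution is critical, with positive variance and finite third moment, and that the steps are symmetric and non-degenerate, with finite variance. There are a constant $\kappa\in(0,\infty)$, depending on the two distributions, and a universal constant $\varrho\in(0,1]$ such that
\[
R(n)\sim\varrho\,\kappa\,n\,(\log n)^{-1/3}.
\]
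Moreover, $\E\big|(\log n)^{1/3}\cR_n-\kappa\Rtree_n\big|=o(n)$.
\end{theorem}

The constant $\kappa$ arises as a limit, and we have no formula for it.

Resistance and volume are the two inputs needed to estimate exit times and heat kernels on graphs of this kind \cite{BJKS08}. To our knowledge, the upper bound of \cite{JM22} was the best available in $d=6$, and no lower bound of the form $n\log^{-C}n$ had been proved. A route to such a bound through pivotal edges is proposed in \cite[Section 1.4]{JM22}. We carry out a version of it as a preliminary step (Lemma \ref{lem:apriori}).

The closest model for which the correction is known is the trace of simple random walk on $\Z^4$. There Shiraishi \cite{S12} found the exponent $1/2$, and Shiraishi and Watanabe \cite{SW26} obtained the exact asymptotics. We take from these papers the idea of comparing length $2n$ with two copies of length $n$. Our intersection estimates follow Lawler's method \cite{L91} of decomposing at a first intersection and showing that a sum of Green functions is concentrated. Schapira \cite{Sch23} and Baran \cite{B24}, among others, have adapted that method to unoriented branching random walks. A loop of a single walk removes a stretch of the path from the circuit. Here a loop puts a stretch of the backbone in parallel with a longer path, so we need the law of the shape of the loop, together with the resistances along it.

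\subsection{Assumptions}

The progeny distribution $p$ has mean $1$, variance $\sigma^2>0$ and finite third moment. A \emph{Galton--Watson tree} always has progeny distribution $p$, and $Z_k$ denotes the size of its $k$-th generation. A \emph{bush} is defined in the same way, except that its root has progeny distribution $\widetilde p(k)=(k+1)p(k+1)$. This has mean $\sigma^2$ and finite variance. The tree conditioned to survive is an infinite backbone $V_0,V_1,\dots$ with an independent bush rooted at each $V_i$. Its first $n$ generations have density $Z_n$ with respect to those of a Galton--Watson tree \cite{LPP95}. In a tree, $h$ denotes height, $\dd$ graph distance, and $u\wedge v$ the last common ancestor.

The step distribution $\bp^1$ on $\Z^6$ is symmetric, has finite variance, and its support generates $\Z^6$. Write $\bp^k$ for its $k$-fold convolution. Independent steps along the edges of a tree define a map $\Phi$, which sends $u$ to its position together with $h(u)$. The trace of the tree has one edge $\{\Phi(u),\Phi(v)\}$ for each edge $\{u,v\}$ of the tree. We abbreviate the resistance between $\Phi(u)$ and $\Phi(v)$ in the trace to $\Reff(u,v)$. Constants $c,C$ depend only on $p$ and $\bp^1$.

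\subsection{Electrical resistance}

We use Rayleigh monotonicity, the triangle inequality, and the principles of Dirichlet and Thomson; see \cite{LP16}. In a finite connected network $G$ with resistance metric $R_G$, the Green function grounded at $z$ is
\[
g^G_z(x,y)=\tfrac12\big(R_G(z,x)+R_G(z,y)-R_G(x,y)\big).
\]
The least energy of a flow with sources $\nu(x)$, balanced at $z$, equals $\sum_{x,y}\nu(x)\nu(y)g^G_z(x,y)$. Hence the resistance from $z$ to a set $S$ is
\begin{equation}\label{e:set}
R_G(z,S)=\min_\nu\sum_{x,y\in S}\nu(x)\nu(y)g_z^G(x,y),
\end{equation}
where $\nu$ ranges over probability measures on $S$.

Next take disjoint networks $G\ni x,z,u$ and $G'\ni y,z',v$, and identify $z$ with $z'$ and $u$ with $v$. Put
\[
B=g^G_z(x,u)+g^{G'}_{z'}(y,v),\qquad D=R_G(z,u)+R_{G'}(z',v).
\]
A unit flow from $x$ to $y$ that sends an amount $\theta$ through $u=v$ has least energy $R_G(x,z)+R_{G'}(z',y)-2\theta B+\theta^2D$. So the resistance between $x$ and $y$ is
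\begin{equation}\label{e:glue}
R_G(x,z)+R_{G'}(z',y)-B^2/D .
\end{equation}
Here $0\le B\le D$, and on this cone $B^2/D$ is a Lipschitz function (with $0/0=0$).

\begin{lemma}\label{lem:short}
In a finite connected multi-graph with unit resistances, shorting a set $S$ of diameter at most $\ell$ lowers the resistance between any two vertices by at most $2\ell$.
\end{lemma}

\begin{proof}
Let $f$ be the voltage of the unit current from $x$ to $y$, so that both $f(x)-f(y)$ and the energy of $f$ equal $R=R_G(x,y)$. No edge carries current more than $1$, so $f(S)$ lies in an interval of length $\ell$. Compose $f$ with a function of slope $0$ on this interval and slope $1$ elsewhere. The result is constant on $S$, has energy at most $R$, and drops by at least $R-\ell$ from $x$ to $y$. By Dirichlet's principle, the new resistance is at least $2(R-\ell)-R$.
\end{proof}

\subsection{A finite approximation}

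A \emph{segment} of length $n$ is a backbone $V_0,\dots,V_n$ with independent bushes rooted at $V_0,\dots,V_{n-1}$. We regard $\{V_n\}$ as a trivial bush. Let $\rho_n=\Reff(V_0,V_n)$ in its trace, and put
\[
\psi(n)=\frac{\E\rho_n}{n},\qquad
\mu(n)=\frac{\sigma^4}{2}\sum_{q=1}^n q^2\,\bp^{2q}(o).
\]
By \eqref{e:lclt} below, $\mu(n)$ is asymptotic to a positive multiple of $\log n$. Our main technical result is the following.

\begin{theorem}\label{thm:main}
There is $\kappa'\in(0,\infty)$ such that
\[
\psi(n)=\kappa'\mu(n)^{-1/3}\big(1+O((\log n)^{-1/60})\big).
\]
In particular, $\psi(n)\sim\kappa(\log n)^{-1/3}$ for some $\kappa\in(0,\infty)$. Also, $\rho_n/\E\rho_n\to1$ in mean.
\end{theorem}

The same factor governs the whole resistance metric.

\begin{theorem}\label{thm:metric}
In the trace of a Galton--Watson tree, for every $\delta>0$,
\[
\bP\Big(Z_n>0,\ \max_{h(x),h(y)\le n}\big|\Reff(x,y)-\psi(n)\dd(x,y)\big|>\delta n\psi(n)\Big)=o(1/n).
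\]
\end{theorem}

We recall that $\E Z_k^r\le C(k+1)^{r-1}$ for $r=1,2,3$. We also use the theorems of Kolmogorov and Yaglom \cite{LPP95}: $\bP(Z_k>0)\sim2/(\sigma^2k)$, and given $Z_k>0$, the law of $2Z_k/(\sigma^2k)$ tends to the standard exponential.

\begin{proof}[Proof of Theorem \ref{thm:expected} assuming Theorems \ref{thm:main} and \ref{thm:metric}]
The event
\[
A_n=\{Z_n>0,\ |\cR_n-\psi(n)\Rtree_n|>2\delta n\psi(n)\}
\]
depends only on the first $n$ generations. Applying \eqref{e:set} in both the tree and its trace, we see from Theorem \ref{thm:metric} that $\bP(A_n)=o(1/n)$ for a Galton--Watson tree. For the tree conditioned to survive, its probability is therefore at most $(\E Z_n^2\,\bP(A_n))^{1/2}=o(1)$. Since $\cR_n\le\rho_n$, the variables $\cR_n/(n\psi(n))$ are uniformly integrable. As $\Rtree_n\le n$, the last assertion of the theorem follows.

It remains to show that $\E\Rtree_n/n$ has a universal positive limit. Conductances of such trees are studied in \cite{Lin17}; the following direct argument suffices here. By \eqref{e:set}, $\Rtree_n=\min_\nu\sum\nu(x)\nu(y)h(x\wedge y)$. Fix $J\ge2$ and let $n_j=\lfloor jn/J\rfloor$. Replace $h(x\wedge y)/n$ by $j/J$, where $j<J$ is maximal with $n_j\le h(x\wedge y)$. This changes $\Rtree_n/n$ by at most $1/J+1/n$. The new quantity is a fixed bounded function of the genealogy of those vertices at heights $n_0,\dots,n_{J-1}$ that have descendants at height $n$.

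That genealogy is a branching process with two types, on and off the backbone. By the theorems of Kolmogorov and Yaglom, its offspring laws in generation $j\le J-2$ converge. With $e,e'$ independent standard exponentials, the limits are as follows. A vertex off the backbone has a Poisson$(e/(J-j-1))$ number of children, conditioned to be positive. A backbone vertex has one backbone child and a Poisson$((e+e')/(J-j-1))$ number of others. These laws do not depend on $p$. Letting $n\to\infty$ and then $J\to\infty$ shows that $\E\Rtree_n/n$ converges to a universal $\varrho$. For $J=2$ the root has just one child with limiting probability $1/4$, so $\varrho\ge1/8$.
\end{proof}

\subsection{Strategy of the proof}

We explain informally where $1/3$ comes from. Suppose that bushes rooted $x$ steps apart meet $q$ generations above the lower root. This creates a loop of length $2q$, which lowers the resistance of the backbone by about $\psi x^2/(2q)$. Summing over such meetings gives a relative loss of
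\[
\sigma^4\,\bp^{2q}(o)\sum_{x<q}\frac{x^2}{2q}\approx\frac13\big(\mu(q)-\mu(q-1)\big).
\]
However, meetings come in clusters of mean size about $\mu(q)$, and a cluster creates only one large loop. Thus $d\log\psi\approx-\frac13\,d\log\mu$.

Sections \ref{sec:scheme} and \ref{sec:intersect} make the statement about clusters precise. Sections \ref{sec:segments} and \ref{sec:branch} show that all parts of the loop have about the same resistance per unit length. Section \ref{sec:main} derives and solves the recursion.

\subsection{Random walk and branching estimates}

Let $\Lambda\supset2\Z^6$ be the group generated by the support of $\bp^2$. The local limit theorem \cite[Section 7]{Sp76}, applied to $\bp^2$ on $\Lambda$, gives
\begin{equation}\label{e:lclt}
\sup_x\bp^k(x)\le C(k+1)^{-3},\qquad \lim_{q\to\infty}q^3\bp^{2q}(o)\in(0,\infty).
\end{equation}
We also have
\begin{equation}\label{e:tv}
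\sum_y|\bp^{2r}(y-x)-\bp^{2r}(y)|\le C|x|\,r^{-1/2},\qquad x\in\Lambda.
\end{equation}
Indeed, if $\bp^2(x)>0$, then $\bp^2$ dominates a multiple of the uniform law on $\{o,x\}$, and the claim for this $x$ reduces to the corresponding bound for a binomial law. Finitely many such $x$ generate $\Lambda$.

\begin{lemma}\label{lem:two}
Consider two paths in a fixed tree, each with at least $D$ edges, whose symmetric difference has $M$ edges. The probability that both have total displacement $o$ is at most $C(D+1)^{-3}(M+1)^{-3}$.
\end{lemma}

\begin{proof}
One path has at least $M/2$ edges that are not on the other. Condition on the steps along the other path, and apply \eqref{e:lclt} twice.
\end{proof}

We compute sums over vertices by \emph{marking}, that is, by the spine decomposition \cite{LPP95}. The expectation of a sum over the vertices $u$ in generation $j$ of a Galton--Watson tree is an expectation for a tree with one marked vertex $u$. In that tree the strict ancestors of $u$ carry independent bushes, and $u$ carries a Galton--Watson tree. The number $\zeta$ of children of an ancestor that lie to the right of the marked line satisfies
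\[
\bP(\zeta=r)=\sum_{k>r}p(k),\qquad \E\zeta=\sigma^2/2,\qquad\E\zeta^2<\infty.
\]
For generation $j\ge1$ of a bush there are two changes. A factor $\sigma^2$ appears, and the number of unmarked children of the root has law $(k+1)\widetilde p(k+1)/\sigma^2$, which has finite mean.

Suppose a path carries independent bushes or Galton--Watson trees, and a vertex $u$ is marked in a given generation of one of them. The result consists of at most three paths with a common end, carrying independent trees whose mean generation sizes are bounded. Hence, under the marked law, for every height $t$,
\begin{equation}\label{e:count}
\E\,\#\{u':h(u')=t,\ \dd(u,u')\le M\}\le C(M+1).
\end{equation}

\section{Recursion Scheme}\label{sec:scheme}

For large $n$ put
\[
L=\log n,\quad\lambda=e^{(\log L)^2},\quad m=\lfloor n\lambda^{-2}\rfloor,\quad m'=\lfloor n\lambda^{-9}\rfloor,\quad\mu=\mu(n),
\]
and let $\ell$ be the power of $2$ in $(n/(2\lambda),n/\lambda]$. A quantity is \emph{negligible} if it is $O(\lambda^{-c})$ for some $c>0$. It remains negligible when multiplied by any fixed power of $L$. Note that $\log\lambda=L^{o(1)}$.

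\begin{definition}
Two independent segments $\cT,\cT'$ are \emph{adjacent} if they are joined at a vertex $O$ which is either the bottom of both backbones, or the top of one and the bottom of the other. We normalize by $\Phi(O)=(o,0)$, so heights may be negative.

A \emph{pair} is $\pi=(u,v)\in\cT\times\cT'$ with $h(u)=h(v)$. Its \emph{type} is $(a,b,t)$, where $t=h(u)$ and $a,b$ are the heights of the roots of the bushes containing $u,v$. Its \emph{length} is
\[
|\pi|=\tfrac12\dd(u,v)=t-\min(a,b,0).
\]
It is an \emph{intersection} if $\Phi(u)=\Phi(v)$. The distance from $\pi$ to $\pi'=(u',v')$ is $\dd(\pi,\pi')=\frac12(\dd(u,u')+\dd(v,v'))$.
\end{definition}

\begin{definition}
Let $\cI$ be the set of intersections with length in $[\ell,n\lambda]$. A pair is \emph{regular} if $t-a>m$, $t-b>m$ and $\ell+m\le|\pi|\le n\lambda-m$.
\end{definition}

A pair within distance $m$ of a regular pair has the same $a,b$, its height differs by at most $m$, and its length lies in $[\ell,n\lambda]$.

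Unless stated otherwise, estimates are uniform in the lengths of the two segments. The expected number of intersections of a given type of length $q$ is at most $C(q+1)^{-3}$. It equals $\sigma^4\bp^{2q}(o)$ if $t>\max(a,b)$ and neither bush is trivial. Since $|a|,|b|\le q$, there are at most $(q+1)^2$ types of length $q$. For $q\ge\ell$, at most $Cmq$ of them have $\min(t-a,t-b)\le m$. Summing over $q$ gives
\begin{equation}\label{e:first}
\E|\cI|\le C\log\lambda,\qquad \E\,\#\{\pi\in\cI\text{ not regular}\}\le C/\lambda.
\end{equation}
If both segments have length at most $k$, then for $r\ge1$,
\begin{equation}\label{e:long}
\E\,\#\{\text{intersections of length}>r\}\le Ck^2/r^2 .
\end{equation}

Give the vertices their Ulam--Harris labels. Order each segment bush by bush, and depth-first from left to right within each bush. Order pairs by $v$ and then by $u$, and let $\pi_*$ be the first element of $\cI$, if there is one. For a label $v$, let $\cF_v$ be generated by the following: the whole of $\cT$ with its steps; the backbone steps of $\cT'$; the offspring numbers of the labels before $v$; and the steps leading to the labels up to and including $v$.

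A random set $\cJ\subset\cI$ is \emph{adapted} if $\{(u,v)\in\cJ\}\in\cF_v$ for all labels $u,v$. Write $\cJ^+=\{\pi\in\cI:\dd(\pi,\cJ)\le m\}$. The next two theorems are proved in Section \ref{sec:intersect}.

\begin{theorem}[Intersections are rare]\label{thm:rare}
For every adapted $\cJ$,
\[
\bP(\cJ\ne\emptyset)\le\frac2\mu\,\E|\cJ^+|+C\lambda^{-c}.
\]
\end{theorem}

In particular $\bP(\cI\neq\emptyset)\le L^{-1+o(1)}$. By \eqref{e:long}, for segments of length at most $n\sqrt\lambda$ we get
\begin{equation}\label{e:rare}
\bP(\text{some intersection has length}\ge\ell)\le L^{-1+o(1)}.
\end{equation}

\begin{theorem}[Intersections form one cluster]\label{thm:cluster}\leavevmode
\begin{itemize}
\item[(i)] $\bP(\dd(\pi,\pi_*)>2m\text{ for some }\pi\in\cI)\le L^{-2+o(1)}$.
\item[(ii)] If $w$ is a function of the type, with values in $[0,n]$ and $1$-Lipschitz in $t$, then
\[
\Big|\,\mu\,\E[w(\pi_*);\cI\ne\emptyset]-\E\sum_{\pi\in\cI}w(\pi)\Big|\le nL^{-1/50+o(1)}.
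\]
\end{itemize}
\end{theorem}

\section{Probability of Intersections}\label{sec:intersect}

\subsection{The first intersection}

Let $\pi=(u,v)$ be regular. For $0\le i,s\le m$, let $u_i$ and $v_s$ be the ancestors of $u$ and $v$ that are $i$ and $s$ generations older. Let $\cB_0$ be the subtree rooted at $u$. For $i\ge1$, let $\cB_i$ be the subtree rooted at $u_i$ with the subtree rooted at $u_{i-1}$ removed. Write $\cB_i(j)$ for generation $j$ of $\cB_i$.

Let $x(u')$ be the spatial displacement from $u$ to $u'$, and $y_s$ the displacement from $v$ to $v_s$. Let $\zeta_s$ be the number of children of $v_s$ to the right of $v_{s-1}$. Put $\zeta_{0,k}=1$, and $\zeta_{s,k}=\zeta_s\mathbf 1_{k\ge1}$ for $s\ge1$. For $r\le m$ define
\begin{equation}\label{e:Gamma}
\Gamma_r(\pi)=\sum_{q=0}^r\ \sum_{\substack{i,j,s,k\ge0\\ i+k=s+j=q}}\zeta_{s,k}\sum_{u'\in\cB_i(j)}\bp^k\big(x(u')-y_s\big).
\end{equation}

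Given $\cF_v$, consider the vertices $v'\ge v$ with $v\wedge v'=v_s$ and $\dd(v_s,v')=k$. The expected number of them at displacement $z$ from $v$ is $\zeta_{s,k}\bp^k(z-y_s)$. Such a vertex has the same height as $u'\in\cB_i(j)$ exactly when $i+k=s+j$, and this number is then $\dd(\pi,(u',v'))$. Therefore, on the event that $\pi$ is a regular intersection,
\begin{equation}\label{e:cond}
\E\big[\#\{\pi'=(u',v')\in\cI:v'\ge v,\ \dd(\pi,\pi')\le r\}\,\big|\,\cF_v\big]=\Gamma_r(\pi).
\end{equation}

When $u$ and $v$ are marked, the data in \eqref{e:Gamma} have a law $\bQ$ that is the same for all regular types. Under $\bQ$, the sequences $(x(u_i))$ and $(y_s)$ are random walks, $\cB_0$ is a Galton--Watson tree, the other $\cB_i$ are bushes, and the $\zeta_s$ are copies of $\zeta$. All of these, and the steps within the $\cB_i$, are independent. Given these data, $\pi$ is an intersection with probability at most $C|\pi|^{-3}$, because the $2|\pi|-2m\ge|\pi|$ steps between $u_m$ and $v_m$ remain free. So for any function $\Xi\ge0$ of the data,
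\begin{equation}\label{e:transfer}
\E\sum_{\pi\in\cI\text{ regular}}\Xi(\pi)\le C(\log\lambda)\,\E_{\bQ}\Xi .
\end{equation}

The following proposition is proved in Section \ref{ssec:conc}.

\begin{proposition}\label{prop:conc}
For $r\in\{m',m\}$, the probability $\bQ(\Gamma_r<\mu/2)$ is negligible, and
\[
\E_{\bQ}\big(|\Gamma_r-\mu|-L^{49/50}\big)_+\le CL^{-1/50}.
\]
\end{proposition}

Call $\pi\in\cI$ \emph{good} if it is regular and $\Gamma_{m'}(\pi)\ge\mu/2$. Let $\cG$ be the event that every element of $\cI$ is good. By \eqref{e:first}, \eqref{e:transfer} and the proposition, $\bP(\cG^c)$ is negligible.

\begin{proof}[Proof of Theorem \ref{thm:rare} assuming Proposition \ref{prop:conc}]
The event that $(u,v)$ is good and is the first element of $\cJ$ belongs to $\cF_v$. On it, $\E[|\cJ^+|\mid\cF_v]\ge\mu/2$ by \eqref{e:cond}. These events are disjoint, and their union contains $\{\cJ\neq\emptyset\}\cap\cG$. Summing over $(u,v)$ proves the theorem.
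\end{proof}

\subsection{Upper bounds on the second moment}

\begin{lemma}\label{lem:second}
We have $\E|\cI|^2\le CL\log\lambda$, and
\begin{align}
\E\,\#\{(\pi,\pi')\in\cI^2:\dd(\pi,\pi')\ge m/2\}&\le C(\log\lambda)^2,\label{e:far}\\
\E\,\#\{(\pi,\pi')\in\cI^2:\pi\text{ regular},\ \dd(\pi,\pi')>m,\ v'\succeq v_{m'}\}&\le C/\lambda,\label{e:mixed}
\end{align}
where $v'\succeq v_{m'}$ means that $v'$ lies in the subtree rooted at $v_{m'}$.
\end{lemma}

\begin{proof}
The paths from $u$ to $v$ and from $u'$ to $v'$ both pass through $O$. Their symmetric difference thus has $2\dd(\pi,\pi')\le4n\lambda$ edges. Given the trees, Lemma \ref{lem:two} bounds the probability that both pairs are intersections by
\[
C\min(|\pi|,|\pi'|)^{-3}\,(\dd(\pi,\pi')+1)^{-3}.
\]
For the first two claims we may assume $|\pi|\le|\pi'|$, by symmetry. Mark $\pi$. There are $2M+1$ possible heights for a pair within distance $M$ of $\pi$, so by \eqref{e:count} the mean number of such pairs is at most $C(M+1)^3$. After summing over the type of $\pi$, each dyadic range of $\dd(\pi,\pi')+1$ contributes at most $C\log\lambda$. There are $O(L)$ ranges in all, and $O(\log\lambda)$ in \eqref{e:far}.

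In \eqref{e:mixed}, the mean number of $v'\succeq v_{m'}$ at any given height is at most $Cm'$. There are at most $C(n\lambda)^3$ types for $\pi$. The expectation is therefore at most
\[
C(n\lambda)^3\ell^{-3}\sum_{M\ge m\text{ dyadic}}m'M^2\cdot M^{-3}\le C\lambda^6m'/m\le C/\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster} assuming Proposition \ref{prop:conc}]
Let $H$ be the number of $\pi\in\cI$ with $\dd(\pi,\pi_*)>m$. We first show that
\begin{equation}\label{e:H}
\E H\le L^{-1+o(1)}.
\end{equation}
By Lemma \ref{lem:second} and Cauchy--Schwarz, $\E[|\cI|;\cG^c]$ is negligible. So we may work on the event $\cG_*$ that $\pi_*$ exists and is good.

On $\cG_*\cap\{\pi_*=(u,v)\}$, write $H=H_1+H_2$, where $H_1$ counts the pairs with $v'\succeq v_{m'}$. By \eqref{e:mixed}, $\E[H_1;\cG_*]$ is negligible. Let $H_0$ be the number of elements of $\cI$ within distance $m'$ of $\pi_*$. All of these have $v'\succeq v_{m'}$. Given $\cF_v$, the variables $H_0$ and $H_2$ thus depend on disjoint collections of unexplored subtrees, and are independent. By \eqref{e:cond} and \eqref{e:far},
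\[
\frac\mu2\,\E[H_2;\cG_*]\le\E[H_0H_2;\cG_*]\le C(\log\lambda)^2 .
\]
This proves \eqref{e:H}.

The set $\cJ=\{\pi\in\cI:\dd(\pi,\pi_*)>2m\}$ is adapted, since $\pi_*$ precedes its elements. As $|\cJ^+|\le H$, Theorem \ref{thm:rare} gives (i).

For (ii), note that on $\cG_*$ we have $|w(\pi)-w(\pi_*)|\le m$ whenever $\dd(\pi,\pi_*)\le m$. Also, the restriction $v'\ge v$ in \eqref{e:cond} is automatic when $\pi=\pi_*$. Hence
\[
\E\sum_{\pi\in\cI}w(\pi)=\E[w(\pi_*)\Gamma_m(\pi_*);\cG_*]+O\big(n\E H+m\E|\cI|+n\E[|\cI|;\cG^c]\big).
\]
The error is at most $nL^{-1+o(1)}$. Finally, by \eqref{e:transfer} and Proposition \ref{prop:conc},
\[
\E[|\Gamma_m(\pi_*)-\mu|;\cG_*]\le L^{49/50}\,\bP(\cI\ne\emptyset)+CL^{-1/50}\log\lambda\le L^{-1/50+o(1)}.
\]
Since $\{\cI\ne\emptyset\}\setminus\cG_*$ has negligible probability, (ii) follows.
\end{proof}

\subsection{Concentration of the cluster size}\label{ssec:conc}

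In this section all probabilities refer to $\bQ$, and $N,K$ are powers of $2$. Fix $r\in\{m',m\}$. For $N\le r$, let $X_N$ be the part of \eqref{e:Gamma} with $N\le q<2N$. For $K\le2N$, let $X_{N,K}$ be the part of $X_N$ with $K\le k+1<2K$.

The term with indices $(i,j,s,k)$ has mean $\E\zeta_{s,k}\,\E|\cB_i(j)|\,\bp^{2q}(o)$. For given $q\ge1$, the $(q-1)^2$ terms with all indices positive have mean $\frac12\sigma^4\bp^{2q}(o)$, and the other $4q$ terms have mean $O(q^{-3})$. Hence
\begin{equation}\label{e:mean}
\E\Gamma_r=\mu(r)+O(1)=\mu+O(\log\lambda).
\end{equation}

\begin{lemma}\label{lem:L2}
$\E X_{N,K}^2\le CK/N$. In particular $\|X_N\|_2\le C$.
\end{lemma}

\begin{proof}
A summand is determined by $(s,u')$. Take two summands, $(s,u')$ and $(s',u'')$, with values $k,k'$. Identify $u$ with $v$, and attach new paths of lengths $k$ and $k'$ to $v_s$ and $v_{s'}$. Given the trees, the mean of the product of the two transition probabilities is the probability that two paths, each of length at least $2N$, have displacement $o$. Their symmetric difference has size
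\[
M=\dd(u',u'')+|s-s'|+k+k'\ge K-1.
\]
By Lemma \ref{lem:two} this probability is at most $CN^{-3}(M+1)^{-3}$. Moreover $\E\zeta_{s,k}\zeta_{s',k'}\le C$.

Fix $s$, mark $u'$, and let $M_0\ge K$ be dyadic. If $M+1<2M_0$, there are at most $CM_0$ choices for $s'$ and $K$ choices for $k'$. These determine the height of $u''$, so by \eqref{e:count} there are on average at most $CM_0$ choices for $u''$. There are at most $CN^2K$ choices of $(i,j,s,k)$. Altogether
\[
\E X_{N,K}^2\le CN^2K\cdot N^{-3}\sum_{M_0\ge K\text{ dyadic}}KM_0^2\cdot M_0^{-3}\le CK/N.\qedhere
\]
\end{proof}

A variance bound alone would just fail to give Proposition \ref{prop:conc}, so we obtain a slightly higher moment after a truncation. For $N\ge\lambda^2$ let
\[
\Omega_N=\Big\{\sum_{N/\lambda\le i\le\min(2N,r)}\big(\zeta_i+|\cB_i(1)|\big)\le4\sigma^2N\Big\}.
\]
Chebyshev's inequality gives $\bQ(\Omega_N^c)\le C/N$. Define $Y_N$ and $Y_{N,K}$ from $X_N$ and $X_{N,K}$ by keeping only the terms with $i,s\ge N/\lambda$ and multiplying by $\mathbf 1_{\Omega_N}$. At most $CN^3/\lambda$ index quadruples are discarded, so
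\begin{equation}\label{e:XY}
0\le\E(X_N-Y_N)\le C/\lambda+\|X_N\|_2\,\bQ(\Omega_N^c)^{1/2}\le C/\lambda.
\end{equation}

\begin{lemma}\label{lem:Lp}
With $\theta=48/23$ we have $\|Y_N\|_\theta\le C$.
\end{lemma}

\begin{proof}
By \eqref{e:lclt}, $Y_{N,K}\le CK^{-3}N\,T\,\mathbf 1_{\Omega_N}$, where $T$ counts the vertices in generations $0,\dots,2N$ of the bushes appearing in $\Omega_N$. Condition on the first generations of these bushes. On $\Omega_N$, $T$ is at most $2N$ plus a sum of at most $CN$ independent copies of $S=Z_0+\dots+Z_{2N}$. Minkowski's inequality gives $\E S^j\le CN^{2j-1}$ for $j=1,2,3$. Expanding the cube gives $\E[T^3;\Omega_N]\le CN^6$, and so $\|Y_{N,K}\|_3\le C(N/K)^3$. As $\frac1\theta=\frac78\cdot\frac12+\frac18\cdot\frac13$, H\"older's inequality and Lemma \ref{lem:L2} give
\[
\|Y_{N,K}\|_\theta\le C(K/N)^{7/16}(N/K)^{3/8}=C(K/N)^{1/16}.
\]
Now sum over $K$.
\end{proof}

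\begin{proof}[Proof of Proposition \ref{prop:conc}]
Split the powers of $2$ in $[\lambda^2,r]$ into $O(\log\lambda)$ classes, such that the ratio of consecutive members of a class is at least $4\lambda^2$. Let $N'<N$ be consecutive members, and put $i_0=2N'$ and $i_1=\lceil N/\lambda\rceil\ge2\lambda i_0$.

The process $D_i=x(u_i)-y_i$ is a random walk with step law $\bp^2$. The variable $Y_N$ is a function of $D_{i_1}$ and of data that are independent of $D_{i_1}$ and of all data with index at most $i_0$. The latter data determine $Y_{N'}$ and its predecessors. By \eqref{e:tv}, the conditional law of $Y_N$ given them differs from its unconditional law by at most $C\E|D_{i_0}|/\sqrt{i_1}\le C\lambda^{-1/2}$ in expected total variation. Coupling successively, we obtain variables $\widetilde Y_N$ with the same marginals as the $Y_N$, independent within each class, such that
\[
\bQ(\widetilde Y_N\ne Y_N\text{ for some }N)\le CL\lambda^{-1/2}.
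\]
By \eqref{e:mean}, \eqref{e:XY} and Lemma \ref{lem:L2}, $\sum_N\E Y_N=\mu+O(\log\lambda)$.

Independent variables $U_j\ge0$ satisfy
\[
\bP\Big(\sum_j(U_j-\E U_j)\le-x\Big)\le\exp\Big(-\frac{x^2}{2\sum_j\E U_j^2}\Big),
\]
as follows from $e^{-y}\le1-y+y^2/2$ for $y\ge0$. Apply this to each class with $x=L^{3/4}$. Since $\Gamma_r\ge\sum_NY_N$, we find that $\Gamma_r\ge\mu-CL^{3/4}\log\lambda$ outside an event of negligible probability. This proves the first claim.

For the second, write $\Gamma_r-\mu=S_0+S_1+S_2$, where
\[
S_0=\sum_{N\ge\lambda^2}(\widetilde Y_N-\E Y_N),\qquad S_2=\sum_{N\ge\lambda^2}(X_N-\widetilde Y_N).
\]
The remainder $S_1$ consists of the $X_N$ with $N<\lambda^2$ and a constant of size $O(\log\lambda)$, so $\|S_1\|_2\le C\log\lambda$. By \eqref{e:XY} and Cauchy--Schwarz, $\E|S_2|$ is negligible. The Marcinkiewicz--Zygmund inequality in each class, with Lemma \ref{lem:Lp}, gives $\|S_0\|_\theta\le CL^{1/2}\log\lambda$. With $x=\frac12L^{49/50}$ we conclude that
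\[
\E(|\Gamma_r-\mu|-2x)_+\le\frac{\E|S_0|^\theta}{x^{\theta-1}}+\frac{\E S_1^2}{x}+\E|S_2|\le L^{-1/46+o(1)}.\qedhere
\]
\end{proof}

\section{Analysis of a Segment}\label{sec:segments}

We first show that errors of size $\ell$ are negligible compared with $n\psi(n)$. As proposed in \cite{JM22}, we count pivotal edges.

\begin{lemma}\label{lem:apriori}
$\psi(n)\ge c(\log n)^{-C}$ for all $n\ge2$.
\end{lemma}

\begin{proof}
Fix $0\le i<n$, and cut a segment of length $n$ at $O=V_{i+1}$ into a lower segment $\cT$ and an upper segment $\cT'$. For $0\le k\le\log_2n$, let $A_k$ be the event that there is an intersection with $2^k\le-a<2^{k+1}$. If no $A_k$ occurs, the image of the edge $\{V_i,V_{i+1}\}$ separates $\Phi(V_0)$ from $\Phi(V_n)$. Since $\rho_n$ is at least the number of separating edges, it suffices to bound $\bP(\bigcap_kA_k^c)$ from below, uniformly in $i$.

Condition on $\cT'$ with its steps, and on the backbone steps of $\cT$. The $A_k$ are then independent. Let $\alpha_k$ be their conditional probabilities. We claim that $\alpha_k\le1-c$. A bush at height $a\le-2$ reaches height $0$ with probability at most $\min(1-c,C/|a|)$, since $p(0)>0$. This proves the claim for $k\ge1$. For $k=0$, with probability at least $c$, all first-generation vertices of the bush at $V_i$ are childless and avoid $\Phi(O)$. Hence $1-\alpha_k\ge e^{-C\alpha_k}$ for all $k$, and Jensen's inequality gives
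\[
\bP\Big(\bigcap_kA_k^c\Big)\ge\exp\Big(-C\sum_k\bP(A_k)\Big).
\]

It remains to show that $\bP(A_k)\le C/(k+1)$, and we may take $k$ large. Use the definitions of Section \ref{sec:scheme} with $2^k$ in place of $n$. There are at most $C2^kq$ types of length $q$ with $-a\le2^{k+2}$. So intersections longer than $2^k\lambda$ contribute at most $C/\lambda$ to $\bP(A_k)$. The remaining ones form the adapted set $\cJ=\{\pi\in\cI:2^k\le-a<2^{k+1}\}$. Elements of $\cJ^+$ have $2^{k-1}\le-a\le2^{k+2}$, so $\E|\cJ^+|\le C\sum_{q\ge2^{k-1}}2^kq^{-2}\le C$. Theorem \ref{thm:rare} completes the proof.
\end{proof}

Cutting a segment into pieces of length $j$ shows that $\rho_k$ is at most $j$ plus a sum of $\lfloor k/j\rfloor$ independent copies of $\rho_j\in[0,j]$. The term $j$ is absent if $j$ divides $k$. In particular,
\begin{equation}\label{e:subadd}
\psi(k)\le\psi(j)+j/k,\qquad\psi(2j)\le\psi(j).
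\end{equation}
Taking $j=\ell$, Hoeffding's inequality gives, for $k\le n\sqrt\lambda$,
\begin{equation}\label{e:upper}
\bP\big(\rho_k>k\psi(\ell)+2n\lambda^{-1/8}\big)\le\exp(-\lambda^{1/4})\le n^{-4}.
\end{equation}

\begin{lemma}\label{lem:slow}
Uniformly in $k\in[\ell,n\lambda]$ we have $|\psi(k)/\psi(n)-1|\le L^{-1+o(1)}$. Uniformly in $0\le k\le n\sqrt\lambda$,
\begin{equation}\label{e:L1}
\E|\rho_k-k\psi(n)|\le(k+n)\,\psi(n)\,L^{-1+o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Cut a segment of length $2n$ at its midpoint $O$. Let $\rho,\rho'$ be the end-to-end resistances of the two halves, each in its own trace, and put
\begin{equation}\label{e:Delta}
\Delta=\rho+\rho'-\rho_{2n}\ge0,\qquad\text{so that}\quad\E\Delta=2n(\psi(n)-\psi(2n)).
\end{equation}
Suppose no intersection has length at least $\ell$. Then the whole trace arises from the two traces, joined at $O$, by identifications within the image of the ball of radius $2\ell$ about $O$. So $\Delta\le C\ell$ by Lemma \ref{lem:short}. Otherwise we use $\Delta\le\rho+\rho'$. By \eqref{e:rare}, \eqref{e:upper} and Lemma \ref{lem:apriori},
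\begin{equation}\label{e:rough}
\psi(2n)\ge\psi(n)-\psi(\ell)L^{-1+o(1)}.
\end{equation}

Let $f(J)=e^{\sqrt J}\psi(2^J)$, and call $J$ a record if $f(J)=\max_{J'\le J}f(J')$. By Lemma \ref{lem:apriori}, $f(J)\to\infty$, so there are arbitrarily large records. Let $J$ be a large record and $n=2^J$. Since $\log(n/\ell)=o(\sqrt J)$, we have $\psi(\ell)\le2\psi(n)$. Then \eqref{e:rough} gives
\[
\psi(2^{J+1})\ge\psi(2^J)\big(1-J^{-1+o(1)}\big),
\]
which implies that $J+1$ is a record too. So this inequality holds for all large $J$. As $\psi(2^J)$ is non-increasing, the values of $\psi$ at the powers of $2$ in $[n\lambda^{-3},n\lambda^3]$ agree up to a factor $1+L^{-1+o(1)}$, for every large $n$. For general $k\in[\ell,n\lambda]$, use \eqref{e:subadd} to compare $\psi(k)$ with the values at powers of $2$ near $k/\lambda$ and $k\lambda$. The additive errors are $O(1/\lambda)$, and the first claim follows.

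For $k\ge\ell$, the first claim and \eqref{e:upper} bound both $|\E\rho_k-k\psi(n)|$ and $\E(\rho_k-k\psi(n))_+$ by the right side of \eqref{e:L1}, which proves it. For $k<\ell$ it follows from $\rho_k\le\ell$ and Lemma \ref{lem:apriori}.
\end{proof}

\section{Analysis of a Branch Point}\label{sec:branch}

From now on write $\psi=\psi(n)$. Consider a segment of length $k\le n$, possibly with an independent Galton--Watson tree attached at $V_k$. For a vertex $u$ put
\[
\varepsilon(u)=\max_{x,y\in\{V_0,V_k,u\}}\big|\Reff(x,y)-\psi\,\dd(x,y)\big|,
\]
where resistances are taken in the trace of this tree.

\begin{lemma}\label{lem:tripod}
Mark a vertex $u$ in generation $j$ of the bush at $V_a$, where $a<k$ and $1\le j\le nL^{1/4}$. Then $\varepsilon(u)>L^{-1/4}n\psi$ with probability at most $L^{-1/2+o(1)}$, uniformly in $a,j,k$.
\end{lemma}

\begin{proof}
The marked tree consists of three paths, from $V_a$ to $V_0$, $V_k$ and $u$, with independent trees attached. Removing the trees attached at $V_a$, $V_k$ and $u$ leaves a tree $\cT^\circ$. Attaching two independent bushes to $\cT^\circ$ at $V_a$ gives a tree $\cT^*$, which is the union of three independent, pairwise adjacent segments.

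Both the marked tree and $\cT^*$ arise from $\cT^\circ$ by adding at most three trees. Each added tree has height less than $\ell$ with probability $1-O(1/\ell)$. Consider vertices $x$ in its first $\ell$ generations and $y$ outside it, with $\dd(x,y)\ge2\ell$ and $\Phi(x)=\Phi(y)$. Counting as in \eqref{e:count}, the expected number of such $(x,y)$ is at most
\[
C\ell\sum_{M\ge\ell\text{ dyadic}}M\cdot M^{-3}\le C/\ell.
\]
Now short the image of each of the balls of radius $3\ell$ about $V_a$, $V_k$ and $u$. With probability $1-O(1/\ell)$, the added trees then contribute only loops and no further identifications. By Lemma \ref{lem:short}, the three resistances in question then differ by $O(\ell)$ between the marked tree and $\cT^*$.

By \eqref{e:rare}, with probability $1-L^{-1+o(1)}$ no two of the three segments of $\cT^*$ have an intersection of length at least $\ell$. In that case Lemma \ref{lem:short} shows that each of the three resistances is, up to $O(\ell)$, the sum of the end-to-end resistances of two segments. By \eqref{e:L1} and Markov's inequality, each end-to-end resistance is within $\frac14L^{-1/4}n\psi$ of $\psi$ times the length of its segment, except with probability $L^{-1/2+o(1)}$. Since $\ell/(n\psi)$ is negligible, the lemma follows.
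\end{proof}

The failure probability in Lemma \ref{lem:tripod} is larger than the probability of a long intersection. We therefore need to bound the chance that the two occur together.

\begin{lemma}\label{lem:joint}
Let $\cT,\cT'$ be the two halves of a segment of length $2n$, in either order, and compute $\varepsilon(u)$ in $\cT$. Then
\[
\bP\big(\varepsilon(u)>2L^{-1/4}n\psi\text{ for some }(u,v)\in\cI\big)\le L^{-6/5+o(1)}.
\]
\end{lemma}

\begin{proof}
The set $\cJ$ of such intersections is adapted, because $\cF_v$ contains all of $\cT$. The function $\varepsilon$ is $2$-Lipschitz on $\cT$, so every $(u,v)\in\cJ^+$ has $\varepsilon(u)>L^{-1/4}n\psi$. By Theorem \ref{thm:rare}, it suffices to show that the expected number of elements of $\cI$ with the latter property is at most $L^{-1/5+o(1)}$.

By \eqref{e:first} and \eqref{e:long}, those that are irregular or longer than $nL^{1/4}$ contribute $O(L^{-1/2})$.

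Next consider types of length $q$ with $\dd(O,v)\le qL^{-1/10}$. If $\cT'$ is the lower half there are none, since then $\dd(O,v)\ge q$. If it is the upper half, they satisfy $0\le b\le t\le qL^{-1/10}$ and $a=t-q$, so there are at most $Cq^2L^{-1/5}$ of them. Their total contribution is at most $CL^{-1/5}\log\lambda$.

For any other type, condition on $\cT$ and its steps. For each $u$, the mean number of $v$ of this type with $\Phi(v)=\Phi(u)$ is at most $C\dd(O,v)^{-3}\le CL^{3/10}q^{-3}$. By Lemma \ref{lem:tripod}, these types contribute at most $L^{3/10-1/2+o(1)}\log\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The convergence of $\rho_n/\E\rho_n$ is contained in \eqref{e:L1}. To find $\psi$, we evaluate $\E\Delta$ in \eqref{e:Delta}. Let $\cT$ be the lower half and $\cT'$ the upper half, so that types satisfy $-n\le a\le0\le b\le\min(t,n)$. The weight
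\[
w(a,b,t)=\frac{(b-a)^2}{2(t-a)}
\]
satisfies the assumptions of Theorem \ref{thm:cluster}(ii). Let $\cE$ be the event that at least one of the following occurs:
\begin{itemize}
\item some intersection has length greater than $n\lambda$;
\item some $\pi\in\cI$ has $\dd(\pi,\pi_*)>2m$;
\item for some $(u,v)\in\cI$, either $\varepsilon(u)$ computed in $\cT$ or $\varepsilon(v)$ computed in $\cT'$ exceeds $2L^{-1/4}n\psi$.
\end{itemize}
By \eqref{e:long}, Theorem \ref{thm:cluster}(i) and Lemma \ref{lem:joint}, $\bP(\cE)\le L^{-6/5+o(1)}$. By \eqref{e:upper} and Lemma \ref{lem:slow}, the event $\cE$ contributes at most $n\psi L^{-6/5+o(1)}$ to $\E\Delta$. The same bound holds for its contribution to $\psi\,\E[w(\pi_*);\cI\ne\emptyset]$.

On $\cE^c\cap\{\cI=\emptyset\}$ we have $\Delta=O(\ell)$, as before. On $\cE^c\cap\{\cI\neq\emptyset\}$, let $\pi_*=(u,v)$ have type $(a,b,t)$. Take disjoint copies of the two traces, and join them only at $O$ and at $\Phi(u)=\Phi(v)$. The whole trace arises from this network by identifications within two sets of diameter $O(\ell)$. One set surrounds $O$ and contains the intersections shorter than $\ell$. The other surrounds $\pi_*$ and contains $\cI$. By Lemma \ref{lem:short} and \eqref{e:glue},
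\[
\Delta=B^2/D+O(\ell).
\]
The bounds on $\varepsilon(u)$ and $\varepsilon(v)$ give
\[
B=\psi\,(b-a)+O(L^{-1/4}n\psi),\qquad D=2\psi\,(t-a)+O(L^{-1/4}n\psi).
\]
As $B^2/D$ is Lipschitz, $\Delta=\psi\,w(\pi_*)+O(L^{-1/4}n\psi)$. This error is incurred with probability at most $L^{-1+o(1)}$. Combining the cases and applying Theorem \ref{thm:cluster}(ii), we obtain
\begin{equation}\label{e:EDelta}
\E\Delta=\frac{\psi}{\mu}\,\E\sum_{\pi\in\cI}w(\pi)+O\big(n\psi L^{-51/50+o(1)}\big).
\end{equation}

Define
\[
F(n)=\frac{\sigma^4}{n}\sum_{0\le a<b<n}\ \sum_{t>b}\frac{(b-a)^2}{2(t-a)}\,\bp^{2(t-a)}(o).
\]
The summand is invariant under a common shift of $a,b,t$. Therefore
\[
2n\big(F(2n)-F(n)\big)=\sigma^4\sum_{-n\le a<0\le b<n}\ \sum_{t>b}w(a,b,t)\,\bp^{2(t-a)}(o).
\]
The right side differs from $\E\sum_{\cI}w$ by $O(n/\lambda)$. Indeed, a type of length $q$ has $w\le q$, so lengths below $\ell$ contribute $O(\ell)$. Irregular elements of $\cI$ and lengths above $n\lambda$ contribute $O(n/\lambda)$, by \eqref{e:first} and \eqref{e:long}. Thus \eqref{e:Delta} and \eqref{e:EDelta} give
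\begin{equation}\label{e:recursion}
\frac{\psi(2n)}{\psi(n)}=1-\frac{F(2n)-F(n)}{\mu(n)}+O\big(L^{-51/50+o(1)}\big).
\end{equation}

Substituting $x=b-a$ and $q=t-a$, we have
\[
F(n)=\sigma^4\sum_{q\ge1}\bp^{2q}(o)\sum_{1\le x<\min(q,n)}\Big(1-\frac xn\Big)\frac{x^2}{2q}.
\]
The inner sum is $q^2/6+O(q+q^3/n)$ for $q\le n$, and $O(n^3/q)$ for $q>n$. By \eqref{e:lclt},
\[
F(n)=\tfrac13\mu(n)+O(1).
\]
In particular $F(2n)-F(n)=O(1)$, and taking logarithms in \eqref{e:recursion} gives
\[
\log\frac{\psi(2n)}{\psi(n)}=-\frac13\log\frac{F(2n)}{F(n)}+O\big(L^{-51/50+o(1)}\big).
\]
The errors are summable along $n=2^J$. Hence $\log\big(\psi(2^J)F(2^J)^{1/3}\big)$ converges to a finite limit, at rate $J^{-1/50+o(1)}$. This proves the theorem for powers of $2$. It extends to all $n$ by Lemma \ref{lem:slow} and the bound $\mu(2n)-\mu(n)=O(1)$.\qed

\section{Proof of Theorem \ref{thm:metric}}

Fix $\delta\in(0,1)$. All vertices considered below have height at most $n$.

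If $y$ is marked and $x$ is an ancestor of $y$, the path between them, with its bushes, is a segment. So by \eqref{e:upper} and Lemma \ref{lem:slow}, the expected number of such pairs with $\Reff(x,y)>\psi\dd(x,y)+\frac12\delta n\psi$ is at most $(n+1)^2n^{-4}$. By the triangle inequality through $x\wedge y$, outside an event of probability $o(1/n)$ we have
\begin{equation}\label{e:allupper}
\Reff(x,y)\le\psi\,\dd(x,y)+\delta n\psi\quad\text{for all }x,y.
\end{equation}

For the lower bound let $r=\lfloor\delta n\rfloor$. A \emph{grid vertex} is one whose height is a multiple of $r$. Call $(x,y)$ \emph{defective} if $\Reff(x,y)<\psi\dd(x,y)-\delta n\psi$. Marking $x$ turns the tree into a segment with a Galton--Watson tree on top. At a given height, the ancestors and descendants of $x$ have mean number $1$. Every other vertex $y$ lies in one of at most $n$ bushes, to which Lemma \ref{lem:tripod} applies. Hence the expected number of defective pairs of grid vertices is $o(n)$. For fixed $\eta>0$, the probability that there are at least $\eta^2n^2$ of them is therefore $o(1/n)$.

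Call a grid vertex \emph{thin} if its number of descendants $r$ generations later lies in $[1,\eta n]$. By the theorems of Kolmogorov and Yaglom, the expected number of thin vertices is at most $C\eta\delta^{-3}/n$ for large $n$.

Suppose that $Z_n>0$, that there is no thin vertex, and that \eqref{e:allupper} holds. If $jr\le h(x)<(j+1)r$, the ancestor of $x$ at height $\max(j-1,0)\,r$ has descendants $r$ generations later, and hence more than $\eta n$ of them. These are grid vertices $x'$ with $\dd(x,x')\le3\delta n$ and $\Reff(x,x')\le4\delta n\psi$. So if some $x,y$ satisfy
\[
\Reff(x,y)<\psi\,\dd(x,y)-15\,\delta n\psi,
\]
then at least $\eta^2n^2$ pairs $(x',y')$ of grid vertices are defective.

The probability in the theorem, with $15\delta$ in place of $\delta$, is thus at most $(C\eta\delta^{-3}+o(1))/n$. Letting $\eta\downarrow0$ completes the proof.\qed

\begin{thebibliography}{99}
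\bibitem{B24} Z.~Baran, Intersections of branching random walks on $\Z^8$. arXiv:2410.13834.
\bibitem{BJKS08} M.T.~Barlow, A.A.~J\'arai, T.~Kumagai and G.~Slade, Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Commun. Math. Phys.} \textbf{278} (2008), 385--431.
\bibitem{JM22} A.A.~J\'arai and D.~Mata L\'opez, Logarithmic correction to resistance. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{58} (2022), 1775--1807.
\bibitem{JN14} A.A.~J\'arai and A.~Nachmias, Electrical resistance of the low dimensional critical branching random walk. \emph{Commun. Math. Phys.} \textbf{331} (2014), 67--109.
\bibitem{L91} G.F.~Lawler, \emph{Intersections of Random Walks}. Birkh\"auser, 1991.
\bibitem{Lin17} S.~Lin, Typical behavior of the harmonic measure in critical Galton--Watson trees. arXiv:1502.05584.
\bibitem{LPP95} R.~Lyons, R.~Pemantle and Y.~Peres, Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. \emph{Ann. Probab.} \textbf{23} (1995), 1125--1138.
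\bibitem{LP16} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.
\bibitem{Sch23} B.~Schapira, Branching capacity of a random walk range. arXiv:2303.17830.
\bibitem{S12} D.~Shiraishi, Exact value of the resistance exponent for four dimensional random walk trace. \emph{Probab. Theory Related Fields} \textbf{153} (2012), 191--232. Correction (with D.A.~Croydon), \textbf{185} (2023), 699--704.
\bibitem{SW26} D.~Shiraishi and S.~Watanabe, Graph distance and effective resistance of the four-dimensional random walk trace. arXiv:2602.17076.
\bibitem{Sp76} F.~Spitzer, \emph{Principles of Random Walk}, 2nd edition. Springer, 1976.
\end{thebibliography}

\end{document}
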